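\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cU}{\mathcal U}
\newcommand{\cW}{\mathcal W}
\newcommand{\cS}{\mathcal S}
\newcommand{\Id}{\mathrm{Id}}
\renewcommand{\Re}{\operatorname{Re}}

\title{Complete Monotonicity of Hankel Determinants\\ and the Unitary Discrete Series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $H_n$ be the determinant on the cone of positive definite Hankel matrices of size $n+1$. We prove that $H_n^{-s}$ is completely monotone, in every size, for all the exponents $s=\frac12,\frac23,\frac34,\frac45,\dots$, as well as for $s\ge1$. For every $n\ge3$ the two smallest positive exponents with this property are exactly $\frac12$ and $\frac23$. As a consequence, permanental processes with these indices exist for the sine kernel and for all Christoffel--Darboux kernels. The proof writes the inverse Laplace transform in terms of a solution of the Knizhnik--Zamolodchikov equations, which is a Gram matrix at integer level.

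\medskip\noindent
\emph{Key words:} complete monotonicity; Hankel determinants; Wallach set; permanental processes; Knizhnik--Zamolodchikov equations.
\end{abstract}

\section{Introduction and main results}

\subsection{Overview}
A smooth function $F$ on an open convex cone is \emph{completely monotone} if $(-1)^k\partial_{v_1}\cdots\partial_{v_k}F\ge0$ for all $k\ge0$ and all vectors $v_1,\dots,v_k$ of the cone. Scott and Sokal~\cite{SS} raised the problem of finding the completely monotone inverse powers of a given polynomial. The classical case is the determinant of a real symmetric matrix of size $n+1$. By Gindikin's theorem (see~\cite{FK,SS}), $\det^{-s}$ is completely monotone exactly for
\begin{equation}\label{eq:Gindikin}
 s\in\tfrac12\Z_{\ge0}\cup[n/2,\infty).
\end{equation}
Only the half-integers work in all sizes, and they come from Gaussian integrals.

In this paper we study the problem for Hankel matrices. We find an infinite sequence of exponents between $\frac12$ and $1$ that work in all sizes. They come from the unitary representations of the affine Lie algebra $\widehat{\mathfrak{sl}}_2$.

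\subsection{Wallach sets of Hankel determinants}
For $\mu=(\mu_0,\dots,\mu_{2n})$ put $H_n(\mu)=\det(\mu_{j+k})_{j,k=0}^n$. Let $\cM_n\subset\R^{2n+1}$ be the cone where this matrix is positive definite. Define
\[
 \cW_n=\{s\ge0:\ H_n^{-s}\text{ is completely monotone on }\cM_n\},
 \qquad
 \cS=\Bigl\{\frac m{m+1}:\ m\in\Z_{\ge0}\Bigr\}\cup[1,\infty).
\]
Restriction from symmetric matrices shows that $\cW_n$ contains the set~\eqref{eq:Gindikin}. Our main result is the following.

\begin{Theorem}\label{th:main}
For every $n\ge1$ we have $\cS\subset\cW_n$.
\end{Theorem}

The substance of the theorem lies in the exponents $\frac23,\frac34,\dots$; the half-line is a short by-product of the method. We complement the theorem with a gap, which shows that the beginning of the sequence is sharp.

\begin{Theorem}\label{th:gap}
For every $n\ge3$ we have $\cW_n\cap[0,\frac23]=\{0,\frac12,\frac23\}$.
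\end{Theorem}

We do not determine $\cW_n$ completely. The exponents in $(\frac23,1)$ that are not of the form $m/(m+1)$ are left undecided here.

\subsection{Permanental processes}
Let $\mathcal K$ be a kernel on $\R$. A \emph{permanental process} with kernel $\mathcal K$ and index $s>0$ is a nonnegative random process $X$ such that
\[
 \mathbb E\exp\Bigl(-\sum_j\lambda_jX(x_j)\Bigr)=\det\bigl(\delta_{jk}+\lambda_j\mathcal K(x_j,x_k)\bigr)^{-s}
\]
for all finite families $x_j\in\R$, $\lambda_j\ge0$; see~\cite{EK}. These are the random intensities of the $\alpha$-permanental point fields of Shirai and Takahashi~\cite{ST}, with $\alpha=1/s$. Br\"and\'en~\cite{Br} disproved their positivity conjecture for general positive definite kernels. For the kernels of random matrix theory we obtain the following.

\begin{Corollary}\label{cor:perm}
Let $0<s\in\cS$. A permanental process of index $s$ exists for every Christoffel--Darboux kernel of a measure on $\R$, and for the sine kernel $\sin(x-x')/(x-x')$. For the sine kernel there is none with $0<s<\frac23$, $s\ne\frac12$.
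\end{Corollary}

\subsection{An explicit formula}
Throughout the paper
\[
 \theta=1-s,\qquad\gamma=2-s.
\]
The inverse Laplace transform of $H_n^{-s}$ lives on the cone of nonnegative polynomials of degree at most $2n$. For $s>\frac12$ we show that it is a function (Theorem~\ref{th:Riesz}). Its value at the monic polynomial with roots $x_j\pm\ii y_j$, where $x_1<\dots<x_n$ and $y_j>0$, is a constant multiple of
\begin{equation}\label{eq:r}
 r=\prod_jy_j^{1-2\gamma}\int\prod_{j<k}(t_k-t_j)^{2\gamma}\prod_{j\ne k}\bigl((t_j-x_k)^2+y_k^2\bigr)^{-\gamma}\prod_j d\nu_\theta(\tau_j),
 \qquad t_j=x_j+\ii y_j\tau_j.
\end{equation}
Here $\nu_\theta$ is the probability measure on $[-1,1]$ proportional to $(1-\tau^2)^{-\theta-1}d\tau$, continued analytically in $\theta$. The sign of $r$ is not visible from~\eqref{eq:r}. We write $r=\operatorname{tr}(KL^{\mathsf T})$, where $L$ is an explicit positive semidefinite matrix of size $2^n$ and $K$ solves the Knizhnik--Zamolodchikov (KZ) equations with parameter $\theta$. For $\theta=1/(\ell+2)$ we identify $K$ with a positive combination of Gram matrices of vectors in unitary modules of level $\ell$.

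\subsection{Relations with previous work}
Micha\l ek, Sturmfels, Uhler and Zwiernik~\cite{MSUZ} studied the Hankel cone as an exponential family. They conjectured that sufficiently negative powers of hyperbolic polynomials are completely monotone; see also~\cite{KMS}. Wei~\cite{Wei} proved this, for all exponents at least $4096N^2$ in $N$ variables. For Hankel determinants that range is contained in~\eqref{eq:Gindikin}. Lin~\cite{Lin} used quadrature coordinates on $\cM_n$ to study the Bernstein--Sato polynomial of $H_n$; similar coordinates appear in Lemma~\ref{lm:field}.

Several ideas below come from conformal field theory. The integral~\eqref{eq:r} is of Dotsenko--Fateev type~\cite{DF}, and the equations~\eqref{eq:BPZ} are the null vector equations of~\cite{BPZ}; see also~\cite{Du}. The integral solutions of the KZ equations are those of Schechtman and Varchenko~\cite{SV}. The formula $r=\operatorname{tr}(KL^{\mathsf T})$ is an elementary form of the coset construction of Goddard, Kent and Olive~\cite{GKO}. Lemma~\ref{lm:transport} is a version of Wassermann's transport formula~\cite{Wa}. The exponents $m/(m+1)$ correspond to the discrete series of Friedan, Qiu and Shenker~\cite{FQS}, and $4\cos^2\pi s$ runs through the discrete indices of Jones~\cite{Jo}. The only results of this theory that we use without proof are recalled in Sections~\ref{sect:KZ} and~\ref{sect:vertex}.

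\subsection{Organization of the paper}
Section~\ref{sect:prelim} fixes notation and recalls known facts. In Section~\ref{sect:integrals} we construct $K$ and $L$. In Section~\ref{sect:Riesz} we compute the Laplace transform of $r$. Theorem~\ref{th:main} is proved in Section~\ref{sect:pos}, Theorem~\ref{th:gap} in Section~\ref{sect:gap}, and Corollary~\ref{cor:perm} in Section~\ref{sect:perm}.

\section{Preliminaries}\label{sect:prelim}

\subsection{Conventions}
We view $\mu$ as the functional on polynomials of degree at most $2n$ given by $\langle\mu,t^k\rangle=\mu_k$. The dual cone of $\cM_n$ is the cone $\cC$ of nonnegative polynomials. The group $\mathrm{SL}_2(\R)$ acts on polynomials, regarded as binary forms of degree $2n$. This action preserves $\cC$ and Lebesgue measure, and the dual action preserves $H=H_n$. We write $\Delta$ for the Vandermonde product.

Let
\[
 \cU=\{z\in\C^n:\ z_j=x_j+\ii y_j,\ x_1<\dots<x_n,\ y_j>0\}.
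\]
The letters $a,b$ range over $\{1,\dots,n,1',\dots,n'\}$. Put $u_j=z_j$, $u_{j'}=\bar z_j$ and $f_u(t)=\prod_a(t-u_a)$. We denote by $\partial_a$ the Wirtinger derivative with respect to $u_a$. The polynomials $cf_u$ with $c>0$ and $z\in\cU$ fill $\cC$ up to a null set. Lebesgue measure on monic polynomials is proportional to $|\Delta(u)|\,dx\,dy$. The argument of $\Delta(u)$ is constant on $\cU$.

\subsection{Laplace transforms}
By the Bernstein--Hausdorff--Widder--Choquet theorem (see~\cite{SS}), a function on $\cM_n$ is completely monotone if and only if it is the Laplace transform of a positive measure on $\cC$.

For $s>n/2$, the Wishart integral shows that $H^{-s}$ is the Laplace transform of the image $R_s$ of the measure
\begin{equation}\label{eq:Wishart}
 \mathrm{const}\cdot(\det Q)^{s-(n+2)/2}\,dQ
\end{equation}
on positive definite real matrices of size $n+1$ under the map $Q\mapsto\sum Q_{jk}t^{j+k}$.

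\begin{Lemma}\label{lm:nested}
We have $\cW_{n+1}\subset\cW_n$, and $\cW_1=\{0\}\cup[\frac12,\infty)$.
\end{Lemma}
\begin{proof}
If $\mu\in\cM_n$, then $(\mu,0,T)\in\cM_{n+1}$ for large $T$. Lift the directions of differentiation in this way. The functions $T^sH_{n+1}(\mu,0,T+T')^{-s}$ of $(\mu,T')$ tend to $H_n(\mu)^{-s}$ with all derivatives as $T\to\infty$. This gives the inclusion. The second claim is~\eqref{eq:Gindikin} for $n=1$.
\end{proof}

\subsection{The KZ equations}\label{sect:KZ}
Let $V=\C^2$ with basis $e_0,e_1$. A subset $S$ of the $2n$ indices gives a basis vector $e_S\in V^{\otimes2n}$, which has $e_1$ in the positions of $S$. Let $P_{ab}$ be the transposition of two factors. Put $\Omega_{ab}=P_{ab}-\frac12=\frac12\sum_\alpha\sigma_a^\alpha\sigma_b^\alpha$, where $\sigma^\alpha$ are the Pauli matrices. We use two forms of the KZ equations:
\begin{align}
 \partial_aF&=\theta\sum_{b\ne a}\frac{\Omega_{ab}}{u_a-u_b}F,\label{eq:KZ0}\\
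 \partial_a\Psi&=\theta\sum_{b\ne a}\frac{P_{ab}-1}{u_a-u_b}\Psi.\label{eq:KZ}
\end{align}
On $\cU$ they are related by $\Psi=|\Delta(u)|^{-\theta/2}F$. Put $h=3\theta/4$. If $F$ solves~\eqref{eq:KZ0} and takes values in $\mathfrak{sl}_2$-invariant tensors, then so does $\prod_ag'(u_a)^hF(g(u))$ for every M\"obius transformation $g$.

We identify each primed factor $V$ with $V^*$ by the invariant symplectic form. A tensor $\Psi=\sum\Psi_Se_S$ then becomes the matrix $K\in\operatorname{End}(V^{\otimes n})$ with entries
\begin{equation}\label{eq:K}
 K_{A,B}=(-1)^{|B|}\Psi_{A\cup(B^c)'},\qquad A,B\subset\{1,\dots,n\}.
\end{equation}
The operators $\Omega_{jk}$ and $\Omega_{j'k'}$ become left and right multiplication by $\Omega_{jk}$, and
\begin{equation}\label{eq:mixed}
 \Omega_{jk'}K=-\frac12\sum_\alpha\sigma_j^\alpha K\sigma_k^\alpha.
\end{equation}
These operators do not change if all Pauli matrices are transposed. Hence the matrix form of the equations is the same for $V$ and for $V^*$.

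\subsection{Vertex operators}\label{sect:vertex}
Let $\ell\ge1$ be an integer, $\theta=1/(\ell+2)$, and $h_p=\theta p(p+2)/4$. For $0\le p\le\ell$ let $\mathcal L_p$ be the irreducible integrable $\widehat{\mathfrak{sl}}_2$-module of level $\ell$ whose energy zero subspace is the $(p+1)$-dimensional module $V_p$. It has a positive definite Hermitian form for which $X(m)^*=X^*(-m)$ and the energy subspaces are orthogonal~\cite[Theorem~11.7]{Kac}. We need two results of Tsuchiya and Kanie~\cite{TK}; see also~\cite{Wa}.

\begin{enumerate}
\item[(V1)] If $0\le p,p'\le\ell$ and $|p-p'|=1$, there is a \emph{vertex operator}
\[
 \varphi_p^{p'}(v,w)=\sum_{k\in\Z}\varphi_k(v)\,w^{k+h_{p'}-h_p-h},\qquad v\in V.
\]
Here $\varphi_k(v)\colon\mathcal L_p\to\mathcal L_{p'}$ raises the energy by $k$, and $[X(m),\varphi(v,w)]=w^m\varphi(Xv,w)$. It can be normalized so that its component $V\otimes V_p\to V_{p'}$ is the orthogonal projection.

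\item[(V2)] The matrix coefficients of a product of vertex operators $\varphi(v_N,w_N)\cdots\varphi(v_1,w_1)$ between vectors of energy zero converge absolutely for $|w_N|>\dots>|w_1|>0$. They satisfy the equations~\eqref{eq:KZ0} in $w_1,\dots,w_N$, with an additional point $0$ carrying the energy zero subspace of the source.
\end{enumerate}

Taking adjoints in the commutation relation shows that $\varphi(v,w)^*=\bar w^{-2h}\varphi^\dagger(\bar v,1/\bar w)$, where $\varphi^\dagger$ is a vertex operator in the opposite direction and $\bar v\in V^*\simeq V$.

\section{Hypergeometric integrals}\label{sect:integrals}

In this section we construct the matrix $K$ and reduce the inequality $r\ge0$ to $K\ge0$.

\subsection{The matrix $K$}
Let $z\in\cU$ and $\Re\theta<0$. Let $t_j=x_j+\ii y_j\tau_j$ run over the segment from $\bar z_j$ to $z_j$. Put
\[
 \Phi=\prod_{j<k}(t_k-t_j)^{2\theta}\prod_{j,k}\bigl((t_j-x_k)^2+y_k^2\bigr)^{-\theta},
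 \qquad
 \omega_S=\sum_{\pi}\prod_j\frac1{t_j-u_{\pi(j)}}.
\]
Here $|S|=n$, and $\pi$ runs over the bijections $\{1,\dots,n\}\to S$. We use principal branches; no base is a negative real number. Define
\[
 \Psi_S=B(\tfrac12,-\theta)^{-n}\int\Phi\,\omega_S\,dt_1\cdots dt_n,
\]
and $\Psi_S=0$ if $|S|\ne n$. Let $K$ be the matrix~\eqref{eq:K}.

We have
\begin{equation}\label{eq:dt}
 \frac{dt_j}{t_j-z_j}=-\frac{(1+\tau_j)\,d\tau_j}{1-\tau_j^2},
 \qquad
 \frac{dt_j}{t_j-\bar z_j}=\frac{(1-\tau_j)\,d\tau_j}{1-\tau_j^2}.
\end{equation}
Therefore $\Psi_S=\prod_jy_j^{-2\theta}\int g_S\,d\nu_\theta^{\otimes n}$, where $g_S$ is entire in $\theta$ and real-analytic for $\tau\in[-1,1]^n$, $x_1<\dots<x_n$, $y\in\R^n$. Now
\[
 \nu_\theta=\frac{\Gamma(\frac12-\theta)}{\sqrt\pi}\cdot\frac{(1-\tau^2)_+^{-\theta-1}}{\Gamma(-\theta)}
\]
is a holomorphic family of even distributions of total mass one for $\Re\theta<\frac12$. This defines $\Psi$ and $K$ for all such $\theta$.

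\begin{Proposition}\label{pr:K}
Let $\Re\theta<\frac12$.
\begin{enumerate}
\item[(i)] The tensor $\Psi$ satisfies~\eqref{eq:KZ} on $\cU$.
\item[(ii)] The matrix $y_j^{2\theta}K$ extends analytically across $y_j=0$. Its value there is
\[
 \prod_{k\ne j}|x_j-z_k|^{-2\theta}\cdot K^{(j)}\otimes\Id_j,
\]
where $K^{(j)}$ is the matrix of the configuration with $z_j$ removed. For the empty configuration $K=1$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(i) By analytic continuation we may assume $\Re\theta\ll0$, so that the endpoints contribute nothing. If $a\notin S$, differentiation multiplies the integrand by $\theta\sum_j(t_j-u_a)^{-1}$. Partial fractions then give the required equation.

Let $a\in S$ and consider a term with $\pi(j)=a$. We may replace $\partial_a$ by $\partial_a+\partial_{t_j}$. This multiplies the term by
\[
 \theta\Bigl(\sum_{k\ne j}\frac1{t_k-u_a}-\sum_{b\ne a}\frac1{t_j-u_b}+\sum_{k\ne j}\frac2{t_j-t_k}\Bigr).
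\]
The summands with $b\notin S$ give the right-hand side of~\eqref{eq:KZ}. The others cancel in the sum over $\pi$, since for $b=\pi(k)$ the function
\[
 \Bigl(\frac1{t_k-u_a}-\frac1{t_j-u_b}+\frac2{t_j-t_k}\Bigr)\frac1{(t_j-u_a)(t_k-u_b)}
\]
is antisymmetric in $t_j$ and $t_k$.

(ii) At $y_j=0$ we have $t_j=x_j$, and the powers of $t_k-x_j$ in $\Phi$ cancel. Since $dt_j=\ii y_j\,d\tau_j$, only terms with $\pi(j)\in\{j,j'\}$ survive. By~\eqref{eq:dt}, integration in $\tau_j$ gives $-1$ if $\pi(j)=j$ and $+1$ if $\pi(j)=j'$. These contributions cancel when $S$ contains both $j$ and $j'$. The remaining ones give the stated matrix.
\end{proof}

\subsection{The function $r$}
Partial fractions in each variable give
\[
 \frac{\Delta(t)^2}{\prod_jf_u(t_j)}=\sum_{|S|=n}c_S\,\omega_S,
 \qquad
 c_S=\frac{(-1)^{n(n-1)/2}}{\prod_{a\in S,\,b\notin S}(u_a-u_b)}.
\]
Since $\gamma=1+\theta$, the function~\eqref{eq:r} satisfies
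\begin{equation}\label{eq:pairing}
 r=\ii^{-n}\sum_Sc_S\Psi_S\qquad(\Re\theta<\tfrac12).
\end{equation}
It follows from~\eqref{eq:r} that $\prod_jy_j^{2\gamma-1}r$ is analytic at $y=0$, with value $\Delta(x)^{-2\gamma}$.

\begin{Lemma}\label{lm:Schur}
If $K$ is positive semidefinite at a point of $\cU$, then $r\ge0$ at this point.
\end{Lemma}
\begin{proof}
The matrix $C_{jk}=\ii/(z_j-\bar z_k)=\int_0^\infty e^{\ii(z_j-\bar z_k)v}\,dv$ is positive semidefinite. Put $p_A=\prod_{j\in A,\,k\notin A}(z_j-z_k)$. By~\eqref{eq:pairing} we have $r=\sum K_{A,B}L_{A,B}$, where
\[
 L_{A,B}=\frac1{p_A\,\overline{p_B}}\prod_{j\in A,\,k\in B}C_{jk}\prod_{j\notin A,\,k\notin B}C_{jk}
\]
for $|A|=|B|$, and $L_{A,B}=0$ otherwise. Indeed, for $|A|=|B|=d$ and $e=n-d$ the total power of $\ii$ is $-n+2d+n(n-1)+2de+e^2-d^2=2e(e-1)+4de$, a multiple of four.

Cauchy's formula gives
\[
 \prod_{j\in A,\,k\in B}C_{jk}=\frac{\det(C_{jk})_{j\in A,\,k\in B}}{\Delta(z_A)\,\overline{\Delta(z_B)}},
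\]
and the same holds for the complements. Exterior powers and entrywise products of positive semidefinite matrices are positive semidefinite. Hence $L\ge0$, and $r=\operatorname{tr}(KL^{\mathsf T})\ge0$.
\end{proof}

\begin{Lemma}\label{lm:rBPZ}
The function $r$ is annihilated by the operators
\begin{equation}\label{eq:BPZ}
 D_a=\partial_a^2+\gamma\sum_{b\ne a}\frac{\partial_a-\partial_b}{u_a-u_b}.
\end{equation}
\end{Lemma}
\begin{proof}
Again assume $\Re\theta\ll0$. Then $r$ is a multiple of the integral of $I=\Delta(t)^{2\gamma}\prod_jf_u(t_j)^{-\gamma}$ over the segments. Direct differentiation gives $D_aI=-\gamma\sum_j\partial_{t_j}\bigl(I/(t_j-u_a)\bigr)$.
\end{proof}

\section{The inverse Laplace transform}\label{sect:Riesz}

Define a function almost everywhere on $\cC$ by $\rho_s(cf_u)=c^{(n+1)s-2n-1}\,r(z)$. The goal of this section is the following theorem.

\begin{Theorem}\label{th:Riesz}
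Let $\Re s>\frac12$. There is a constant $\kappa(s)\ne0$ such that
\[
 \int_{\cC}e^{-\langle\mu,f\rangle}\rho_s(f)\,df=\kappa(s)\,H(\mu)^{-s}
\]
for all $\mu\in\cM_n$. The integral converges absolutely.
\end{Theorem}

We first treat large real $s$, by showing that $R_s$ and $r$ solve the same boundary value problem. Then we estimate $r$ and continue analytically in $s$.

\subsection{Differential equations}
For a complex polynomial $g$ of degree less than $2n$, define a quadratic vector field $\Xi_g$ on the space of functionals by
\[
 \langle\Xi_g(\mu),f\rangle=\Bigl\langle\mu\otimes\mu,\ \frac{f(t)g(t')-f(t')g(t)}{t-t'}\Bigr\rangle.
\]
These fields are Hamiltonian for the Atiyah--Hitchin bracket on rational functions (cf.~\cite{FG}), although we do not use this.

\begin{Lemma}\label{lm:field}
We have $\operatorname{div}\Xi_g=-2\langle\mu,g'\rangle$ and $\Xi_g\log H=-\langle\mu,g'\rangle$.
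\end{Lemma}
\begin{proof}
Let $g=t^l$. The coefficient of $t^k$ in $(t^kt'^l-t'^kt^l)/(t-t')$ is $-t'^{\,l-1}$ if $k<l$, and zero otherwise. Summing over $k$, and over the two factors of $\mu\otimes\mu$, gives the first formula.

By Gauss quadrature it suffices to check the second formula at $\mu=\sum_{j=1}^nw_j\delta_{t_j}+w_0\delta_\infty$, where $\delta_\infty$ is the coefficient of $t^{2n}$. There $H=w_0w_1\cdots w_n\Delta(t)^2$. In these coordinates $\Xi_g$ is given by
\[
 \dot w_0=0,\qquad \dot t_j=w_jg(t_j),\qquad
 \frac{\dot w_j}{w_j}=2\sum_{k\ne j}\frac{w_kg(t_k)}{t_j-t_k}-w_jg'(t_j).
\]
The double sum in $\sum_j\dot w_j/w_j$ cancels the derivative of $\log\Delta(t)^2$.
\end{proof}

\begin{Proposition}\label{pr:RBPZ}
Let $s>2n+5$. Then $R_s$ has a $C^2$ density. The function $z\mapsto R_s(f_u)$ is real-analytic on $\cU$ and is annihilated by all $D_a$.
\end{Proposition}
\begin{proof}
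For $\mu^0\in\cM_n$ we have $|H(\mu^0+\ii v)|\ge\mathrm{const}\cdot(1+|v|)$. Hence $R_s(f)$ is a constant multiple of the integral of $e^{\langle\mu,f\rangle}H(\mu)^{-s}$ over $\Re\mu=\mu^0$, and it is of class $C^2$.

Take $f=f_u$ and $g=g_a=f_u/(t-u_a)$. Then $\langle\Xi_g(\mu),f\rangle=\langle\mu,g\rangle^2$. By Lemma~\ref{lm:field},
\[
 \operatorname{div}\bigl(e^{\langle\mu,f\rangle}H^{-s}\,\Xi_g\bigr)=\bigl(\langle\mu,g\rangle^2-\gamma\langle\mu,g'\rangle\bigr)e^{\langle\mu,f\rangle}H^{-s}.
\]
Integrating, we get $(\partial_g^2-\gamma\partial_{g'})R_s=0$ at the point $f_u$, the directions being held fixed. This is the equation $D_aR_s=0$, because
\[
 \partial_af_u=-g_a,\qquad\partial_ag_a=0,\qquad\sum_{b\ne a}\frac{g_a-g_b}{u_a-u_b}=g_a'.
\]
Finally, $\sum_aD_a^*D_a$ is elliptic with analytic coefficients. Its solutions are therefore analytic.
\end{proof}

\subsection{Polynomials close to a square}
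Fix $x^0$ with $x_1^0<\dots<x_n^0$. Call a function \emph{of boundary type} if near $(x,y)=(x^0,0)$ it equals $\prod_jy_j^{1-2\gamma}\,G(x,y)$ with $G$ analytic.

\begin{Proposition}\label{pr:large}
For $s>2n+5$ the function $R_s(f_u)$ is a nonzero multiple of $r$ on $\cU$.
\end{Proposition}
\begin{proof}
Both functions are analytic, are not identically zero, and are annihilated by all $D_a$. The function $r$ is of boundary type. So it suffices to prove the next two lemmas.
\end{proof}

\begin{Lemma}
The function $R_s(f_u)$ is of boundary type.
\end{Lemma}
\begin{proof}
Complete the square with respect to the leading coefficient in~\eqref{eq:Wishart}. We find that $R_s$ on monic polynomials is proportional to the density of the image of $(\det A)^{s-(n+2)/2}\,dA\,dp$ under
\[
 f=p(t)^2+\sum_{j,k=0}^{n-1}A_{jk}t^{j+k}.
\]
Here $p$ is monic of degree $n$ and $A\ge0$. This map is proper. Its fiber over $p_0^2$, where $p_0=\prod(t-x_j^0)$, is the single point $(p_0,0)$. So only a neighborhood of this point matters.

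In this neighborhood write $p=\prod(t-\xi_j)$ and
\[
 f=p(t)^2\Bigl(1+\sum_{j,k}\frac{\varrho_j\varrho_kE_{jk}}{(t-\xi_j)(t-\xi_k)}\Bigr),
\]
where $\varrho_j>0$, and $E\ge0$ has unit diagonal. The measure becomes the product of a power of $\Delta(\xi)$, of $\prod_j\varrho_j^{2s-2}\,d\varrho\,d\xi$, and of a finite measure on the compact set of matrices $E$.

Substitute $t=\xi_j+\varrho_j\zeta_j$ in $f=0$. At $\varrho=0$ the resulting equation is $\zeta_j^2+1=0$. Hence $f$ has the roots $z_j=\xi_j+\varrho_j\zeta_j$, where $\zeta_j$ is analytic in $(\xi,\varrho,E)$ and equals $\ii$ at $\varrho=0$. Thus $(\xi,\varrho)\mapsto(x,y)$ is an analytic local diffeomorphism, uniformly in $E$, and $\varrho_j/y_j$ is analytic and positive. The image measure is therefore $\prod_jy_j^{2s-2}\,dx\,dy$ times an analytic function. It remains to divide by $|\Delta(u)|$, which is $\prod_jy_j$ times a positive analytic function.
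\end{proof}

\begin{Lemma}
For $s>\frac32$ the functions of boundary type annihilated by all $D_a$ form a space of dimension at most one.
\end{Lemma}
\begin{proof}
Grade by the total degree in $y$. Up to terms that do not lower the degree, $D_j$ and $D_{j'}$ are
\[
 -\frac14\Bigl(\partial_{y_j}^2+\frac{2\gamma}{y_j}\partial_{y_j}\Bigr)
 \mp\frac\ii2\Bigl(\partial_{x_j}+\sum_{k\ne j}\frac{2\gamma}{x_j-x_k}\Bigr)\partial_{y_j}.
\]
The first bracket sends $y_j^{1-2\gamma+m}$ to $m(m+1-2\gamma)\,y_j^{-1-2\gamma+m}$. Since $1-2\gamma>0$, the lowest nonzero homogeneous component of $G$ is independent of $y$. So a solution is determined by $G(x,0)$. The lowest term of the equation given by $D_j-D_{j'}$ shows that $G(x,0)$ is proportional to $\Delta(x)^{-2\gamma}$.
\end{proof}

\subsection{Integrability}
\begin{Proposition}\label{pr:int}
For $\Re\theta<\frac12$ the function $|r\,\Delta(u)|$ is integrable over bounded subsets of $\cU$, with a majorant that is locally uniform in $\theta$.
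\end{Proposition}
\begin{proof}
Let $Y\to\C^{2n}$ be the minimal wonderful model of the arrangement of diagonals~\cite{DCP}. It is smooth and proper over $\C^{2n}$. Its boundary is a normal crossing divisor, with a component $Y_T$ for each set $T$ of at least two indices. The function $u_a-u_b$ has divisor $\sum_{T\ni a,b}Y_T$, and the form $du$ vanishes to order $|T|-2$ along $Y_T$.

The antiholomorphic involution $u_j\leftrightarrow\bar u_{j'}$ lifts to $Y$, and $\cU$ lies in its fixed locus. By properness we may work near one fixed point. Let $\delta_T$ be local equations of the components through it. On the fixed locus we may take them to be real coordinates, if $T$ is preserved by the involution, and pairs of conjugate complex coordinates otherwise. So it is enough to bound the density by $\prod_T|\delta_T|^{e_T}$ with all $e_T>-1$.

Put $M=|T|$ and $N_T=\sum_{a<b\in T}(1-P_{ab})$. This operator is Hermitian. By the Clebsch--Gordan decomposition its eigenvalues are $k(M-k+1)$ for $0\le k\le M/2$. The connection form of~\eqref{eq:KZ} is $-\theta\sum_TN_T\,d\log\delta_T$ plus a holomorphic form.

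Up to a unit, each $\delta_T$ is a Laurent monomial in the differences $u_a-u_b$, and these have bounded continuous arguments on $\cU$. Also $\cU$ is semialgebraic, so it has finitely many local components. Hence near our point $\Psi$ is given by finitely many flat sections on bounded sectors. Gr\"onwall's inequality along the radial directions yields
\[
 \|\Psi\|\le\mathrm{const}\cdot\prod_T|\delta_T|^{-\theta_+k(M-k+1)},
 \qquad k=\lfloor M/2\rfloor,\quad\theta_+=\max(\Re\theta,0).
\]
The coefficients $c_S$ have poles of order at most $k(M-k)$ along $Y_T$. By~\eqref{eq:pairing} we may take
\[
 e_T=\binom M2+M-2-k(M-k)-\theta_+k(M-k+1).
\]
If $M=2k$, then $e_T+1=(1-\theta_+)k(k+1)-1$. If $M=2k+1$, then $e_T+1=(1-\theta_+)k(k+2)$. Both are positive for $\theta_+<\frac12$.
\end{proof}

\subsection{Proof of Theorem~\ref{th:Riesz}}
By Proposition~\ref{pr:large} and homogeneity, $\rho_s$ is proportional to $R_s$ for large real $s$. It is then $\mathrm{SL}_2(\R)$-invariant. Since its values are holomorphic in $s$, it is invariant for all $\Re s>\frac12$.

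Every nonzero element of $\cC$ can be moved by $\mathrm{SL}_2(\R)$ to a polynomial of degree exactly $2n$. Thus Proposition~\ref{pr:int} shows that $\rho_s$ is locally integrable on $\cC\setminus\{0\}$, locally uniformly in $s$. By homogeneity its Laplace transform converges absolutely on $\cM_n$ and is holomorphic in $s$.

The product of this transform with $H(\mu)^s$ is independent of $\mu$ for large real $s$, and hence for $\Re s>\frac12$. It is nonzero, because $r\not\equiv0$ and the Laplace transform is injective.\qed

\section{Positivity}\label{sect:pos}

We now prove that $K\ge0$ when $\theta<0$ or $\theta=1/(\ell+2)$. By continuity we may assume that the heights $y_j$ are distinct. In both cases we argue by induction on $n$, moving the lowest point to the real axis.

\subsection{Negative values of $\theta$}
\begin{Proposition}\label{pr:neg}
If $\theta<0$, then $K$ is positive definite at all points of $\cU$ with distinct heights.
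\end{Proposition}
\begin{proof}
Translate all the points upwards, $z_j\mapsto z_j+\ii v$. By~\eqref{eq:KZ} and~\eqref{eq:mixed},
\[
 \frac{dK}{dv}=-\theta\sum_{j,k}C_{jk}\Bigl(K+\sum_\alpha\sigma_j^\alpha K\sigma_k^\alpha\Bigr),
\]
where $C\ge0$ is the matrix from Lemma~\ref{lm:Schur}. The right-hand side maps positive semidefinite matrices to positive semidefinite matrices. By Picard iteration, positive definiteness is preserved as $v$ increases.

The matrix $K$ is Hermitian, as the substitution $\tau\mapsto-\tau$ in its definition shows. By Proposition~\ref{pr:K}(ii) and induction, it is positive definite when the configuration is translated so that its lowest point is close to the real axis.
\end{proof}

\subsection{Integer level}
Let $\theta=1/(\ell+2)$ with $\ell\ge1$, and use the notation of Section~\ref{sect:vertex}.

\begin{Proposition}\label{pr:level}
The matrix $K$ is positive semidefinite on $\cU$.
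\end{Proposition}

We begin with one pair of conjugate points. Define
\[
 \lambda_p^{p+1}=\frac{\Gamma(1-2\theta)\,\Gamma(1-(p+1)\theta)}{\Gamma(1-\theta)\,\Gamma(1-(p+2)\theta)},
 \qquad
 \lambda_p^{p-1}=\frac{\Gamma(1-2\theta)\,\Gamma(1+(p+1)\theta)}{\Gamma(1-\theta)\,\Gamma(1+p\theta)}.
\]
These numbers are positive when both indices lie in $[0,\ell]$, and $\lambda_\ell^{\ell+1}=0$. For $0<|w|<1$ consider the Hermitian form on $V\otimes\mathcal L_p$ given by
\[
 O_w(v\otimes\xi,\,v'\otimes\xi')=\sum_{p'}\lambda_p^{p'}\bigl\langle\varphi_p^{p'}(v,w)\xi,\ \varphi_p^{p'}(v',w)\xi'\bigr\rangle.
\]
The sum is over $p'=p\pm1$ in $[0,\ell]$, and forms are linear in the first argument.

\begin{Lemma}\label{lm:transport}
For vectors of finite energy, the values of $(1-|w|^2)^{2h}O_w$ extend real-analytically across $|w|=1$. On this circle the extension is the standard Hermitian form of $V\otimes\mathcal L_p$.
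\end{Lemma}
\begin{proof}
First take $\xi,\xi'\in V_p$. Each summand, without its coefficient $\lambda_p^{p'}$, is given by an invariant operator $T$ on $V\otimes V_p$ that depends only on $\varsigma=|w|^2$. Let $\Pi_\pm$ be the projections onto $V_{p\pm1}$. By (V2),
\[
 \varsigma\frac{dT}{d\varsigma}=\theta\Bigl(\frac p2\Pi_+-\frac{p+2}2\Pi_-\Bigr)T+\frac{\theta\varsigma}{2(1-\varsigma)}\sum_\alpha\sigma^\alpha T\sigma^\alpha.
\]
For $p=0$ this gives $T=(1-\varsigma)^{-2h}\Id$, and $\lambda_0^1=1$.

For $p\ge1$ write $T=\varsigma^{p\theta/2}(1-\varsigma)^{-2h}(A\Pi_++B\Pi_-)$. Since $\sum_\alpha\sigma^\alpha T\sigma^\alpha=2\,\Id\otimes\operatorname{tr}_VT-T$, we obtain
\[
 A'=\frac{p\theta(B-A)}{(p+1)(1-\varsigma)},
 \qquad
 B'=-\frac{(p+1)\theta B}\varsigma+\frac{(p+2)\theta(A-B)}{(p+1)(1-\varsigma)}.
\]
Note that $0<(p+1)\theta<1$. By the normalization in (V1), the summands with $p'=p+1$ and $p'=p-1$ are the Frobenius solutions
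\[
 (A,B)=(1,0)+O(\varsigma),\qquad (A,B)=\varsigma^{-(p+1)\theta}\bigl((0,1)+O(\varsigma)\bigr).
\]
Eliminating $B$ gives the hypergeometric equation
\[
 \varsigma(1-\varsigma)A''+\bigl((p+1)\theta-(1+(p-1)\theta)\varsigma\bigr)A'+p\theta^2A=0.
\]
Hence the solution that is analytic at $\varsigma=1$ with $A=B=1$ there has
\[
 A={}_2F_1(-\theta,p\theta;1-2\theta;1-\varsigma).
\]
By Gauss's connection formula, its coefficients in the two Frobenius solutions are $\lambda_p^{p+1}$ and $\lambda_p^{p-1}$. For $p=\ell$ the first solution is not provided by a vertex operator, but then its coefficient vanishes. This proves the lemma in energy zero.

In general, (V1) and unitarity give
\begin{multline*}
 O_w(v\otimes X(m)\xi,\,v'\otimes\xi')-O_w(v\otimes\xi,\,v'\otimes X^*(-m)\xi')\\
 =\bar w^{-m}O_w(v\otimes\xi,\,X^*v'\otimes\xi')-w^mO_w(Xv\otimes\xi,\,v'\otimes\xi').
\end{multline*}
By induction on the total energy, this relation expresses all values through those in energy zero, with Laurent polynomials in $w,\bar w$ as coefficients. For $|w|=1$ the standard form satisfies the same relation, since both sides vanish. The lemma follows.
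\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:level}]
Fix $z\in\cU$ with distinct heights. Put $g(u)=(u-\ii\Lambda)/(u+\ii\Lambda)$ and $w_j=g(z_j)$. Then
\begin{equation}\label{eq:Cayley}
 g(\bar z_j)=1/\bar w_j,\qquad g'(z_j)g'(\bar z_j)=-|g'(z_j)|^2/\bar w_j^2,\qquad 1-|w_j|^2=2y_j|g'(z_j)|.
\end{equation}
Order the indices as $j_1,\dots,j_n$ by decreasing height. Choose $\Lambda>\max_jy_j$ so large that $0<|w_{j_1}|<\dots<|w_{j_n}|<1$. This order persists when the lowest point descends vertically.

Consider a path $0=p_0,p_1,\dots,p_n$ in $[0,\ell]$ with steps $\pm1$. For $v=v_1\otimes\dots\otimes v_n$ put
\[
 X_{p_\bullet}(v)=\varphi_{p_{n-1}}^{p_n}(v_{j_n},w_{j_n})\cdots\varphi_{p_0}^{p_1}(v_{j_1},w_{j_1})\,\mathbf 1,
\]
where $\mathbf 1\in\mathcal L_0$ is the vacuum vector. By (V2) this vector has finite norm. The matrix
\[
 G_{A,B}=\sum_{p_\bullet}\ \prod_{k=1}^n\lambda_{p_{k-1}}^{p_k}\cdot\bigl\langle X_{p_\bullet}(e_A),X_{p_\bullet}(e_B)\bigr\rangle
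\]
is positive semidefinite. By (V2) it equals $\prod_j\bar w_j^{-2h}F(w,1/\bar w)$, where $F$ is an invariant solution of~\eqref{eq:KZ0}. By M\"obius covariance and~\eqref{eq:Cayley}, the positive semidefinite matrix
\[
 \widetilde K=2^{2n\theta}\,|\Delta(u)|^{-\theta/2}\prod_j|g'(z_j)|^{2h}\cdot G
\]
solves~\eqref{eq:KZ}. We prove by induction on $n$ that $\widetilde K=K$.

Put $j=j_n$ and let $y=y_j$ decrease to zero. We claim that $(1-|w_j|^2)^{2h}G$ is analytic at $y=0$, with value $G^{(j)}\otimes\Id_j$. Here $G^{(j)}$ is the matrix of the other $n-1$ points.

To deduce this from Lemma~\ref{lm:transport}, decompose by energy the vectors produced by the first $n-1$ vertex operators. Multiply the component of energy $k$ by $\eta^k$ in the first argument of the form, and multiply the contribution of energy $k'$ in the second argument by $\eta'^{k'}$. We obtain a function $G(y;\eta,\eta')$, holomorphic near the closed unit bidisc, with $G(y;1,1)=G$.

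Up to powers of $\eta$ and $\eta'$, and separately for each path, this operation rescales the other points. So $G(y;\eta,\eta')$ satisfies a linear differential equation in $y$ whose coefficients are holomorphic in $\eta,\eta'$. At $y=0$ this equation has a simple pole with residue $\theta\Omega_{jj'}$. The eigenvalues $-2h$ and $\theta/2$ of the residue differ by $2\theta\notin\Z$. Therefore
\[
 G(y;\eta,\eta')=y^{-2h}G_1(y;\eta,\eta')+y^{\theta/2}G_2(y;\eta,\eta'),
\]
with $G_1$ and $G_2$ holomorphic. Apply Lemma~\ref{lm:transport} to each Taylor coefficient in $\eta,\eta'$. It shows that $G_2=0$ and determines $G_1(0;\eta,\eta')$. Setting $\eta=\eta'=1$ proves the claim.

By the claim and~\eqref{eq:Cayley}, the matrix $y^{2\theta}\widetilde K$ is analytic at $y=0$, with value
\[
 \prod_{k\ne j}|x_j-z_k|^{-2\theta}\cdot\widetilde K^{(j)}\otimes\Id_j.
\]
By Proposition~\ref{pr:K}(ii) and induction, $y^{2\theta}(K-\widetilde K)$ is analytic and vanishes at $y=0$. But $K-\widetilde K$ satisfies an equation in $y$ with a simple pole and exponents $-2\theta$ and $0$. Neither exponent lies in $-2\theta+\Z_{>0}$, so $K=\widetilde K$.
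\end{proof}

\subsection{Proof of Theorem~\ref{th:main}}
The exponents $0,\frac12,1$ belong to~\eqref{eq:Gindikin}. Every other $s\in\cS$ has $\theta<0$ or $\theta=1/(\ell+2)$ with $\ell\ge1$. Then $K\ge0$ by Propositions~\ref{pr:neg} and~\ref{pr:level}, so $\rho_s\ge0$ by Lemma~\ref{lm:Schur}. Theorem~\ref{th:Riesz} now shows that $\kappa(s)>0$ and that $H^{-s}$ is the Laplace transform of a positive measure.\qed

\section{The gap below $2/3$}\label{sect:gap}

We show that $r$ changes sign when three roots collide at the vertices of an equilateral triangle. Let $n=3$ and $\omega=e^{2\pi\ii/3}$. Put
\[
 z_j=\ii-\ii\varepsilon v_j,\qquad(v_1,v_2,v_3)=(\bar\omega,1,\omega).
\]
This configuration lies in $\cU$ for small $\varepsilon>0$.

\begin{Proposition}\label{pr:triangle}
For $\frac13<\theta<\frac12$ we have
\begin{equation}\label{eq:limit}
 \lim_{\varepsilon\to0}\varepsilon^{4+6\theta}\,r
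 =2^{1-4\gamma}\sqrt3\,\Bigl(\frac{\Gamma(\theta+\frac23)\,\Gamma(\frac12-\theta)}{3\sqrt\pi\,\Gamma(\frac23)}\Bigr)^2\cos\Bigl(\frac\pi6+\pi\theta\Bigr).
\end{equation}
\end{Proposition}
\begin{proof}
We first prove the formula for $-\frac23<\theta<0$, that is, for $\frac13<\gamma<1$. Write $t_j=x_j+\ii\eta_j$ and $B=B(\frac12,1-\gamma)$. Then
\[
 B^3r=\int\Delta(t)^{2\gamma}\prod_jf_u(t_j)^{-\gamma}\,d\eta.
\]
Consider the region $\eta_j>\eta_k>\eta_l$. Put $d_m^\pm=y_m\mp\eta_m$ and $b(d)=(d(d+\varepsilon)^2)^{-\gamma}$. Up to constant factors,
\begin{gather*}
 |f_u(t_m)|^{-\gamma}\lesssim b(d_m^+)\,b(d_m^-),\\
 |t_j-t_k|\lesssim d_k^++\varepsilon,\qquad
 |t_k-t_l|\lesssim d_k^-+\varepsilon,\qquad
 |t_j-t_l|\lesssim(d_j^-+\varepsilon)(d_l^++\varepsilon).
\end{gather*}
So the integrand is bounded by a multiple of $(d_k^+d_k^-d_j^-d_l^+)^{-\gamma}\,b(d_j^+)\,b(d_l^-)$. The part where $d_j^+$ or $d_l^-$ exceeds $M\varepsilon$ therefore contributes $O\bigl(\varepsilon^{2-6\gamma}(M^{1-3\gamma}+\varepsilon^{3\gamma-1})\bigr)$. On the remaining part we rescale $d_j^+$ and $d_l^-$ by $\varepsilon$ and use dominated convergence.

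After multiplication by $\varepsilon^{6\gamma-2}$, the contribution of this region tends to
\[
 2^{-4\gamma}\,B\,q^{e}\,A_j\overline{A_l},
 \qquad q=e^{\ii\pi\gamma},\qquad
 A_j=\int_{v_j+\R_{>0}}\prod_m(v-v_m)^{-\gamma}\,dv.
\]
In the exponent $e$, each pair of indices counts $+1$ if the larger index has the larger $\eta$, and $-1$ otherwise. We have $A_2=\frac13B(\gamma-\frac13,1-\gamma)$. Rotating the rays of integration gives $A_3=\overline{A_1}=\omega q^{-2}A_2$.

The orders $(j,k,l)=(3,2,1),(3,1,2),(2,3,1)$ have $e=3,1,1$. The other three orders give the complex conjugate terms. Hence
\[
 \sum q^eA_j\overline{A_l}=2A_2^2\,\Re\frac{\omega^2+2\omega}q=2\sqrt3\,A_2^2\cos\Bigl(\frac\pi6+\pi\theta\Bigr).
\]
This is~\eqref{eq:limit} for $-\frac23<\theta<0$.

Along our curve, equation~\eqref{eq:KZ} has a simple pole at $\varepsilon=0$ with exponents $0$, $-3\theta$, $-6\theta$. The coefficients $c_S$ have poles of order at most four. So on the connected domain $\Re\theta<\frac12$, $6\theta\notin\Z$, we have
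\[
 \varepsilon^4r=\varepsilon^{-6\theta}a_0(\varepsilon,\theta)+\varepsilon^{-3\theta}a_1(\varepsilon,\theta)+a_2(\varepsilon,\theta),
\]
with $a_0,a_1,a_2$ holomorphic near $\varepsilon=0$. For irrational $\theta\in(-\frac23,0)$, the first part of the proof identifies $a_0(0,\theta)$ with the right-hand side of~\eqref{eq:limit}. This identity extends to the whole domain. For $\theta>0$ the first term dominates, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gap}]
By Theorem~\ref{th:main} and Lemma~\ref{lm:nested}, it suffices to show that $\cW_3$ does not meet $(\frac12,\frac23)$. For such $s$ the limit~\eqref{eq:limit} is negative. On the other hand, $\prod_jy_j^{2\gamma-1}r$ has a positive limit as $y\to0$. Thus no nonzero multiple of $\rho_s$ is nonnegative almost everywhere. By Theorem~\ref{th:Riesz} and the uniqueness of Laplace transforms, $s\notin\cW_3$.
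\end{proof}

\section{Permanental processes}\label{sect:perm}

Corollary~\ref{cor:perm} follows from Theorems~\ref{th:main} and~\ref{th:gap} together with the next statement.

\begin{Proposition}
Let $s>0$.
\begin{enumerate}
\item[(i)] If $s\in\cW_n$, then a permanental process of index $s$ exists for every Christoffel--Darboux kernel of rank $n+1$.
\item[(ii)] A permanental process of index $s$ exists for the sine kernel if and only if $s\in\bigcap_n\cW_n$.
\end{enumerate}
\end{Proposition}
\begin{proof}
(i) Let $\mu\in\cM_n$ be the moment sequence of the measure. Let $p_0,\dots,p_n$ be its orthonormal polynomials, so that $\mathcal K(x,x')=\sum_kp_k(x)p_k(x')$. Computing the Hankel determinant in this basis gives
\[
 H\Bigl(\mu+\sum_j\lambda_j\delta_{x_j}\Bigr)=H(\mu)\det\bigl(\delta_{jk}+\lambda_j\mathcal K(x_j,x_k)\bigr).
\]
Let $R$ be the positive measure with Laplace transform $H^{-s}$. The random polynomial with law $H(\mu)^se^{-\langle\mu,f\rangle}R(df)$ is the required process.

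(ii) For the Chebyshev kernels, $n^{-1}\mathcal K(x/n,x'/n)$ tends to the sine kernel. So existence follows from~(i), the continuity theorem for Laplace transforms, and Kolmogorov's extension theorem.

Conversely, let $\mathcal K$ be the sine kernel and fix distinct points $x_1,\dots,x_N$ with $N>n$. Since $\mathcal K(x,x')=\frac12\int_{-1}^1e^{\ii(x-x')v}\,dv$, Andr\'eief's identity gives
\[
 \det\bigl(\mathcal K(\varepsilon x_j,\varepsilon x_k)\bigr)_{j,k\in J}=\varepsilon^{m(m-1)}\bigl(c_m\Delta(x_J)^2+o(1)\bigr),
 \qquad m=|J|,\quad c_m>0.
\]
Expand $\det\bigl(\delta_{jk}+\varepsilon^{-2n-1}\lambda_j\mathcal K(\varepsilon x_j,\varepsilon x_k)\bigr)$ in principal minors. The exponent $m(m-1)-m(2n+1)$ has its unique minimum at $m=n+1$. After rescaling, the determinant therefore tends to
\[
 \sum_{|J|=n+1}\Delta(x_J)^2\prod_{j\in J}\lambda_j=H_n\Bigl(\sum_j\lambda_j\delta_{x_j}\Bigr).
\]
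If the process exists, the power $-s$ of this polynomial is completely monotone in $\lambda\in\R_{>0}^N$. By Gauss quadrature, any finitely many elements of $\cM_n$ are nonnegative combinations of one finite family of functionals $\delta_{x_j}$. Hence $s\in\cW_n$.
\end{proof}

\end{document}
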